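# Sharp multivariate Berry–Esseen bounds for exchangeable pairs and Stein kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Berry–Esseen theorem over all convex sets for multivariate exchangeable pairs. It requires no boundedness, contains no logarithm, and has optimal dependence on the dimension. It gives the rate $d/\sqrt n$, recently shown to be optimal for independent sums, for nonlinear statistics of independent variables and of random permutations. We also prove that, in every dimension, the total variation distance to the Gaussian is at most an absolute constant times the Stein discrepancy.

## 1. Introduction

Throughout, $Z$ is a standard normal vector in $\mathbb R^d$, independent of everything else. We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, and $\|X\|_p=(E|X|^p)^{1/p}$. The letters $c,C$ denote positive **absolute** constants. The convex distance is
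$$d_c(X,Y)=\sup_{A\text{ convex Borel}}|P(X\in A)-P(Y\in A)|.$$

### Previous results

Reinert and Röllin [RR] developed multivariate normal approximation for exchangeable pairs satisfying
$$E[W'-W\mid W]=-\Lambda W+R_0,\qquad \Lambda\text{ invertible}.\tag{1.1}$$
For convex sets, their bound gives $n^{-1/4}$ where $n^{-1/2}$ is expected, with an unspecified dependence on $d$. The best later results known to me are as follows.

- **General couplings.** Fang and Röllin [FR] obtain the rate $n^{-1/2}$ for bounded couplings. For a normalized sum of $n$ vectors of length $\sqrt d$, their leading term is $d^{13/4}/\sqrt n$. Shao and Zhang [SZ] treat unbounded pairs when $d=1$.
- **Functions of independent variables.** Kasprzak and Peccati [KP] obtain $n^{-1/2}$ with a prefactor $d^4$. For an independent sum plus a small remainder, Cai, Yang and Zhang [CYZ] obtain the leading term $d^{5/4}/\sqrt n$.
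- **Independent sums.** Ling [L] removed the factor $d^{1/4}$ from Bentkus's bound [Be]. Improving on [FK], Zhilova [Z] proved $d_c(\sum\xi_i,Z)\le C(\sum E|\xi_i|^4)^{1/2}$ for standardized sums, and showed that the resulting rate $d/\sqrt n$ is optimal. Both proofs use independence.
- **Stein kernels.** The Stein discrepancy bounds the Wasserstein distance [LNP]. It bounds $d_c$ up to a power of $d$ [NPY]. For $d>1$, the total variation bounds of [NPS, LNP, HMP] need further assumptions, such as finite Fisher information or a Wiener chaos structure.

### Main results

Call square-integrable random vectors $(W,W',G)$ in $\mathbb R^d$ an *antisymmetric triple* if
$$(W,W',G)\overset d=(W',W,-G).$$
This is Stein's antisymmetric-function setting. Put $D=W'-W$, let $\mathcal F$ be any $\sigma$-field for which $W$ is measurable, and define
$$R=-2E[G|\mathcal F]-W,\qquad \mathcal E=E[GD^T|\mathcal F]-I_d,\qquad B=\big\|E[GG^T|\mathcal F]\big\|_{\rm op}\,E[|D|^6|\mathcal F].$$
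Under (1.1), take $G=\frac12\Lambda^{-1}D$ and $\mathcal F=\sigma(W)$. Then $R=-\Lambda^{-1}R_0$.

**Theorem 1.** *For every antisymmetric triple and every $b>0$,*
$$d_c(W,Z)\le C\Big(\|R\|_2+\|\mathcal E\|_2+(db)^{1/4}+E(B/b-1)_+\Big).$$

One usually takes $b$ of the order of $EB$.

**Theorem 2.** *Let $W$ be square-integrable. Let $\tau$ be a random matrix such that $E[Wg(W)]=E[\tau\nabla g(W)]$ for all smooth bounded $g$ with bounded gradient. Then*
$$d_{TV}(W,Z)\le C\,\|\tau-I_d\|_2 .$$

The term $(db)^{1/4}$ in Theorem 1 cannot be improved, even when the other terms are negligible.

**Theorem 3.** *For every $d$ there are antisymmetric triples, indexed by small $r>0$, such that $\|R\|_2+\|\mathcal E\|_2=O(r^2)$ as $r\to0$, $B\le Cr^4$ almost surely, and $d_c(W,Z)\ge c\,d^{1/4}r$.*

### Consequences

**Corollary 4 (bounded pairs).** *If an exchangeable pair satisfies (1.1) and $|D|\le r$, then*
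$$d_c(W,Z)\le C\Big(\|\Lambda^{-1}R_0\|_2+\big\|\tfrac12\Lambda^{-1}E[DD^T|W]-I_d\big\|_2+(\|\Lambda\|_{\rm op}\|\Lambda^{-1}\|_{\rm op})^{1/4}\sqrt d\,r\Big).$$

In the next two corollaries, $EW=0$ and $\operatorname{Cov}W=I_d$. The dimension does not appear in the bounds.

**Corollary 5 (independent inputs).** *Let $W=\Psi(X_1,\dots,X_n)$ with independent $X_i$. Let $\Delta_i$ denote the change caused by replacing $X_i$ with an independent copy. Put $r=\max_i\|\Delta_i\Psi\|_{12}$ and $\bar r=r+\max_j\sum_{i\ne j}\|\Delta_i\Delta_j\Psi\|_{12}$. Then*
$$d_c(W,Z)\le C\sqrt n\,r\bar r .$$

For example, let $W=\sum_\alpha\psi_\alpha$, where each term depends on at most $k$ inputs. Suppose the $L^{12}$ norms of the terms involving any given input sum to at most $A\sqrt{d/n}$. Then $d_c(W,Z)\le CkA^2d/\sqrt n$. This covers runs and $U$-statistics.

**Corollary 6 (permutations).** *Let $W=\Psi(\pi)$ with $\pi$ uniform on $S_n$. Suppose that, for all $\pi$ and all transpositions $\sigma$, and all transpositions $\sigma'$ disjoint from $\sigma$,*
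$$|\Psi(\sigma\pi)-\Psi(\pi)|\le r,\qquad|\Psi(\sigma\sigma'\pi)-\Psi(\sigma\pi)-\Psi(\sigma'\pi)+\Psi(\pi)|\le r_2 .$$
*Then $d_c(W,Z)\le C\sqrt n\,r(r+nr_2)$.*

This applies to the double-indexed statistics discussed in [RR],
$$W=\sum_i a_{i\pi(i)}+\sum_{i\ne j}a_{ij\pi(i)\pi(j)}.$$
If $|a_{ik}|\le\alpha$ and $|a_{ijkl}|\le\alpha/n$, the bound is $C\sqrt n\,\alpha^2$. At the usual scale $\alpha\asymp\sqrt{d/n}$, this is $d/\sqrt n$. The bound derived from [FR] is $d^{13/4}/\sqrt n$, already for single-indexed statistics; see [TYD].

**Corollary 7 (total variation).**

*(a) If the components of $W$ are multiple Wiener–Itô integrals of arbitrary orders and $\operatorname{Cov}W=I_d$, then*
$$d_{TV}(W,Z)\le C\big(E|W|^4-E|Z|^4\big)^{1/2}.$$

*(b) Let $U$ be Haar distributed on $O(n)$, and let $\operatorname{tr}(A_iA_j^T)=n\delta_{ij}$ for $i,j\le d$. Then $W=(\operatorname{tr}A_iU)_{i\le d}$ satisfies $d_{TV}(W,Z)\le Cd/n$.*

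The constant in (a) depends neither on $d$ nor on the orders. Part (b) was known in Wasserstein distance [CM] and for $d=1$ [M]. Convergence in total variation was known for submatrices [St].

Zhilova [Z, Theorem 1.4] gives i.i.d. isotropic vectors of length $\sqrt d$ whose normalized sum has $d_c\ge c\min(1,d/\sqrt n)$. Thus Corollaries 4 and 5 are attained, up to a constant, whenever $d\le\sqrt n$. For independent sums her upper bound needs fewer moments than ours, and we do not improve it.

### Outline

We add Gaussian noise $sZ$ to $W$. Section 2 converts antisymmetry into an identity for the smoothed density. Section 3 handles large $s$ in total variation, by an energy estimate with a cutoff. Section 5 lowers $s$ by a recursion and then removes the noise using convexity.

The use of Stein identities along the heat flow comes from [NPS, LNP, Bo]. Gaining an order from exchangeability appears in [Bo, FK], and recursions for convex sets appear in [G, Be]. The main new steps are the cutoff estimate and the removal of the noise.

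## 2. An identity for the smoothed vector

Write $Y_s=W+sZ$. We may assume $EB<\infty$, since otherwise Theorem 1 is trivial.

**Lemma 8.** *For each $s>0$ there is a random vector $F_s$ with $E[|F_s|^2|\mathcal F]\le5Bs^{-6}$ such that, for all bounded measurable $g$,*
$$E[(s^{-1}Z-W)\,g(Y_s)]=E[V_s\,g(Y_s)],\qquad V_s:=R+F_s-s^{-1}\mathcal EZ.\tag{2.1}$$

*Proof.* Put $a=D/s$, $\;e_a=\exp(a\cdot Z-|a|^2/2)$ and $\bar g(w)=Eg(w+sZ)$. By antisymmetry,
$$E\Big[G\,1_{|a|\le1}\Big(\bar g(W)+\bar g(W')-4\bar g\big(\tfrac{W+W'}2\big)\Big)\Big]=0 .$$
After shifting $Z$, this reads $E[G\,1_{|a|\le1}(1+e_a-4e_{a/2})\,g(Y_s)]=0$. Define
$$k=2+a\cdot Z+1_{|a|\le1}(1+e_a-4e_{a/2}),\qquad F_s=E[Gk\mid\mathcal F,Z].$$
Then
$$E[F_sg(Y_s)]=E[G(2+a\cdot Z)g(Y_s)]=E\big[\big(-W-R+s^{-1}(I_d+\mathcal E)Z\big)g(Y_s)\big],$$
which is (2.1).

For fixed $a$, consider the Hermite expansion $e_a=\sum_mH_m$. Its terms are orthogonal, $H_m$ is homogeneous of degree $m$ in $a$, and $EH_m^2=|a|^{2m}/m!$. Also $H_0=1$ and $H_1=a\cdot Z$.

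If $|a|\le1$, then $k=\sum_{m\ge3}(1-2^{2-m})H_m$, so $E_Zk^2\le|a|^6$. If $|a|>1$, then $E_Zk^2=4+|a|^2\le5|a|^6$. Finally, Cauchy–Schwarz in each direction gives
$$|F_s|^2\le\|E[GG^T|\mathcal F]\|_{\rm op}\,E[k^2|\mathcal F,Z].\qquad\square$$

Let $\phi_t$ be the $N(0,tI_d)$ density, and put $\phi=\phi_1$. Let $p_t=E\phi_t(\cdot-W)$ be the density of $Y_{\sqrt t}$, and set
$$j_t(y)=(1+t)\nabla p_t(y)+y\,p_t(y).$$
Since $s^{-1}Z-W=(1+s^2)s^{-1}Z-Y_s$, identity (2.1) is equivalent to
$$\int g\,j_{s^2}=-E[V_s\,g(Y_s)].\tag{2.2}$$

## 3. The total variation estimate

**Proposition 9.** *Let $W,R,\mathcal E$ be square-integrable and jointly independent of $Z$. Suppose (2.1) holds for all $s>0$. For $t_0>0$, put*
$$\eta^2=\|R\|_2^2+\|\mathcal E\|_2^2+\int_{t_0}^\infty\|F_{\sqrt t}\|_2^2\,dt .$$
*Then $\int|p_{t_0}-\phi_{1+t_0}|\le C\eta$.*

*Proof.* Suppressing $t$, write
$$p=p_t,\qquad\gamma=\phi_{1+t},\qquad M=\frac{E[\mathcal E\,\phi_t(\cdot-W)]}{p},\qquad v=\nabla\log\frac p\gamma=\frac{j_t}{(1+t)p}.$$
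In this proof, $\|\cdot\|$ is the norm of $L^2(p_t)$. Since $M(Y_{\sqrt t})=E[\mathcal E|Y_{\sqrt t}]$, we have $\|M\|\le\|\mathcal E\|_2$. Also $\|v\|<\infty$, because $v(Y_{\sqrt t})$ is a conditional expectation of $Y_{\sqrt t}/(1+t)-Z/\sqrt t$.

**Step 1: the energy of $M$.** If $p$ and $pU$ both solve the heat equation and $\Phi$ is smooth, the chain rule gives
$$(\partial_t-\tfrac12\Delta)\big(p\,\Phi(U)\big)=-\tfrac12\,p\sum_k\nabla^2\Phi(U)[\partial_kU,\partial_kU].\tag{3.1}$$
Take $U=M$ and $\Phi=|\cdot|^2$. Integrate over a compact time interval against spatial cutoffs $\zeta(y/\ell)\uparrow1$. The Laplacian term tends to zero as $\ell\to\infty$, since $p|M|^2$ is integrable. Monotone convergence gives
$$\int_0^\infty\|\nabla M\|^2\,dt\le\|\mathcal E\|_2^2.\tag{3.2}$$

**Step 2: the energy of $v$ where $M$ is small.** Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Put $\chi=\chi_0(|M|)$. The first two derivatives of $M\mapsto\chi_0(|M|)$ have operator norm at most $C$. In particular, $|\nabla\chi|\le C|\nabla M|$.

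Let $m(y)=E[R+F_{\sqrt t}\mid Y_{\sqrt t}=y]$. With the divergence taken row by row, (2.2) says
$$(1+t)\,pv=-pm-\operatorname{div}(pM).$$
Put $u=\sqrt{p/\gamma}$, so that $\nabla u=\frac12uv$. For a matrix field $N$, put $\nabla^*N=-\gamma^{-1}\operatorname{div}(\gamma N)$. For scalar $\psi$ we have $\nabla^*(\psi N)=\psi\nabla^*N-N\nabla\psi$. Applying this rule twice gives
$$\chi u\big((1+t)v+\tfrac12Mv+m\big)=\nabla^*(\chi uM)+uM\nabla\chi.\tag{3.3}$$

The Gaussian divergence inequality [Nu, Proposition 1.3.1], applied to each row, states that
$$\int|\nabla^*N|^2\gamma\le\int\Big(\frac{|N|^2}{1+t}+|\nabla N|^2\Big)\gamma .$$
On the support of $\chi$ we have $|M|\le\frac12$. Hence
$$|\nabla(\chi uM)|\le u\big(C|\nabla M|+\tfrac14\chi|v|\big),\qquad \tfrac12\chi|Mv|\le\tfrac14\chi|v|.$$
Take $L^2(\gamma)$ norms in (3.3) and move the two terms $\frac14\|\chi v\|$ to the left. For almost every $t$,
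$$(t+\tfrac12)\|\chi v\|\le\|m\|+\|M\|+C\|\nabla M\|.$$
Together with (3.2), this gives
$$\int_{t_0}^\infty\|\chi v\|^2\,dt\le C\eta^2.\tag{3.4}$$

**Step 3: conclusion.** Apply (3.1) with $U=(M,x)$, where $x=\gamma/p$, and with
$$\Phi(M,x)=\chi_0(|M|)^2\beta(x),\qquad\beta(x)=\frac x{1+x}.$$
We have $\nabla x=-xv$, and the functions $\beta$, $x\beta'$, $x^2\beta''$ are bounded. So the right side of (3.1) is at most $Cp(|\nabla M|^2+\chi^2|v|^2)$ in absolute value. Integrating as in Step 1, and using (3.2) and (3.4), shows that
$$J(t)=\int\chi^2\frac{p\gamma}{p+\gamma}$$
varies by at most $C\eta^2$ on $[t_0,\infty)$.

Deleting $\chi^2$ changes $J(t)$ by at most $\int_{|M|>1/4}p\le16\|\mathcal E\|_2^2$. Therefore
$$T(t):=\int\frac{(p-\gamma)^2}{p+\gamma}=2-4\int\frac{p\gamma}{p+\gamma}$$
also varies by at most $C\eta^2$. As $t\to\infty$, we have $T(t)\le\int|p-\gamma|\to0$. Thus $T(t_0)\le C\eta^2$. Finally, $(\int|p-\gamma|)^2\le2T$ by Cauchy–Schwarz. $\square$

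**Proof of Theorem 2.** Apply the hypothesis to $w\mapsto Eg(w+sZ)$. This gives (2.1) with $R=F_s=0$ and $\mathcal E=\tau-I_d$. Apply Proposition 9 and let $t_0\downarrow0$. Total variation is lower semicontinuous under weak convergence, so the bound passes to the limit. $\square$

## 4. Two Gaussian lemmas

The boundary of a convex set is Gaussian-null. Its closure can be approximated from outside by polyhedra, and its interior from inside. So the convex distance to a nondegenerate Gaussian is a supremum over nonempty polyhedra
$$K=\{y:\ n_i\cdot y\le h_i\text{ for all }i\},$$
with finitely many distinct unit normals $n_i$. Put $\Gamma=d^{1/4}$ and define the *gauge* of $K$ by
$$f(y)=\max_i\frac{n_i\cdot y-h_i}{c_i},\qquad c_i=1+\frac{|h_i|}\Gamma.$$
This function is convex and 1-Lipschitz, and $K=\{f\le0\}$.

Set $\xi=0$ on $K$. Off $K$, set $\xi(y)=n_i/c_i$, where $i$ is the first maximizing index. Then $\xi(y)$ is a subgradient of $f_+$ at $y$, and
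$$|\xi|\le1,\qquad y\cdot\xi(y)\le f_+(y)+\Gamma.\tag{4.1}$$
The weights $c_i$ are chosen to obtain (4.1). The next lemma shows that they preserve the usual anti-concentration bound.

**Lemma 10.** *For all $\rho>0$, we have $P(|f(Z)|\le\rho)\le C\Gamma\rho$.*

*Proof.* It suffices to bound the density of $f(Z)$ by $C\Gamma$ at almost every $r\in[-\frac12,\frac12]$. Let $K_r=\{f\le r\}$, with outer normal $n$. By the coarea formula, this density is $\int_{\partial K_r}c_i\phi$, where $i$ labels the facet.

On facet $i$ we have $y\cdot n=h_i+rc_i$, so $c_i\le2+2|y\cdot n|/\Gamma$. Ball's theorem [Ba] gives $\int_{\partial K_r}\phi\le4\Gamma$. It remains to show that $\int_{\partial K_r}|y\cdot n|\phi\le C\Gamma^2$.

By the divergence theorem,
$$\int_{\partial K_r}(y\cdot n)\phi=\int_{K_r}(d-|y|^2)\phi\le\sqrt{2d}.$$
For the negative part we argue as in [Na]. The outward normal half-cylinders over the facets are disjoint, so
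$$1\ge\int_{\partial K_r}\phi(y)\int_0^\infty e^{-x\,y\cdot n-x^2/2}\,dx\ge\int_{\partial K_r}(y\cdot n)_-\,\phi .$$
Hence $\int_{\partial K_r}|y\cdot n|\phi\le\sqrt{2d}+2$. $\square$

**Lemma 11.** *Fix $x\in\mathbb R^d$ and $s>0$, and let $Y=x+sZ$.*

*(a) $P(Y\in K)\,P(Y\notin K)\le C\big(Ee^{-|f(Y)|/s}\big)^2$.*

*(b) If $w>0$ and $\log w$ is $(1/s)$-Lipschitz, then $Ew(Y)^2\le e^2(Ew(Y))^2$.*

*Proof.* For 1-Lipschitz $\psi$, Gaussian concentration gives $Ee^{\lambda(\psi(Z)-E\psi(Z))}\le e^{\lambda^2/2}$. Taking $\lambda=2$ and using Jensen's inequality proves (b).

For (a), let $\mu=|Ef(Y)|/s$. By concentration, the left side is at most $e^{-\mu^2/2}\le e^{2-2\mu}$. By Jensen's inequality, $Ee^{-|f(Y)|/s}\ge e^{-\mu-1}$. $\square$

## 5. Proof of Theorem 1

Let $\delta$ be the sum of the four terms in the theorem. Put
$$\varepsilon=\delta/\Gamma\ge b^{1/4},\qquad\theta=(\sqrt B/\varepsilon^2-1)_+.$$
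Then $\|R\|_2$, $\|\mathcal E\|_2$ and $E\theta^2$ are at most $\delta$, and $EB\le(1+\delta)\varepsilon^4$.

Let $L\ge2$ be an absolute constant, to be fixed in Step 2. Until then, the constants $C$ do not depend on $L$. We may assume $\delta\le(2L)^{-2}$. Set
$$s_0=L\varepsilon,\qquad s_*=\varepsilon/\sqrt\delta .$$
Thus $2s_0\le s_*\le1$ and $\Gamma^2s_*^2=\delta$.

Let $\kappa(s)=d_c(Y_s,\sqrt{1+s^2}\,Z)$, and write $\kappa=\kappa(s_0)$. Convolution contracts $d_c$, so $\kappa(s)$ is nonincreasing. For $s\le s_*$, Pinsker's inequality gives $d_{TV}(\sqrt{1+s^2}\,Z,Z)\le\sqrt d\,s^2\le\delta$. Hence
$$d_c(Y_s,Z)\le\kappa+\delta\qquad(s_0\le s\le s_*).\tag{5.1}$$
Each set $\{|f|\le x\}$ is a difference of nested convex sets. So (5.1) and Lemma 10 give, for every gauge $f$,
$$Ee^{-|f(Y_s)|/\rho}\le C(\Gamma\rho+\kappa)\qquad(s_0\le s\le s_*,\ \rho\ge\varepsilon).\tag{5.2}$$

For $s\le1$, Lemma 8 gives
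$$\sigma_s:=s\,E[|V_s|^2|\mathcal F]^{1/2}\le|R|+|\mathcal E|+3(\varepsilon/s)^2(1+\theta).$$
Let $\omega\in[0,1]$ be $\mathcal F$-measurable. Cauchy–Schwarz and the inequality $\theta\omega\le\theta^2+\omega$ yield
$$E[\sigma_s\omega]\le2\delta\sqrt{E\omega}+6(\varepsilon/s)^2(\delta+E\omega).\tag{5.3}$$

### Step 1: noise of size $s_*$

By Lemma 8, $\int_{s_*^2}^\infty\|F_{\sqrt t}\|_2^2\,dt\le5\varepsilon^4/s_*^4=5\delta^2$. Proposition 9 therefore gives $\kappa(s_*)\le C\delta$.

### Step 2: noise of size $s_0$

Fix a polyhedron $K$ and let $H(t)=P(Y_{\sqrt t}\in\sqrt{1+t}\,K)$. Differentiating the density of $Y_{\sqrt t}/\sqrt{1+t}$ gives
$$H'(t)=\frac1{2(1+t)}\int_{\sqrt{1+t}\,K}\operatorname{div}j_t .$$
Since $(yp_t)*\phi_t=yp_{2t}+t\nabla p_{2t}$, we have $j_{2t}=j_t*\phi_t$.

Let $s_0\le\sqrt2\,s\le s_*$. Put $K'=\sqrt{1+2s^2}\,K$ and $g=1_{K'}*\phi_{s^2}$. Integration by parts and (2.2) give
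$$|H'(2s^2)|\le|E[V_s\cdot\nabla g(Y_s)]|.$$
Now $s\nabla g(y)=E[Z\,1_{K'}(y+sZ)]$, so Bessel's inequality gives $s^2|\nabla g|^2\le g(1-g)$. By concavity of $x(1-x)$ and Lemma 11(a),
$$s^2E[|\nabla g(Y_s)|^2|\mathcal F]\le P(Y_{\sqrt2s}\in K'|\mathcal F)\,P(Y_{\sqrt2s}\notin K'|\mathcal F)\le C\omega^2 .$$
Here $\omega=E[\exp(-|f(Y_{\sqrt2s})|/(\sqrt2s))\mid\mathcal F]$, and $f$ is the gauge of $K'$. Using (5.2), (5.3) and $\delta\le\Gamma s$, we obtain
$$s^2|H'(2s^2)|\le CE[\sigma_s\omega]\le C\delta\sqrt{\Gamma s+\kappa}+C(\varepsilon/s)^2(\Gamma s+\kappa).$$

Integrate against $ds/s$ over $[s_0/\sqrt2,\,s_*/\sqrt2]$, use Step 1, and take the supremum over $K$. This gives
$$\kappa\le C\delta+C\delta\sqrt\kappa\,\log(1/\delta)+C\kappa/L^2 .$$
Fix $L$ so that the last term is at most $\kappa/4$. The middle term is at most $\kappa/4+C\delta^2\log^2(1/\delta)$. Therefore
$$\kappa\le C\delta.\tag{5.4}$$

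### Step 3: removing the noise, lower bound

Fix a polyhedron $K$ with gauge $f$. If $W\notin K$, then $P(Y_{s_0}\in K|\mathcal F)\le\frac12$, by separation. So Lemma 11(a), (5.2) and (5.4) give
$$P(W\notin K,\ Y_{s_0}\in K)\le C\,Ee^{-|f(Y_{s_0})|/s_0}\le C\delta.$$
By (5.1), it follows that $P(W\in K)\ge P(Z\in K)-C\delta$.

### Step 4: removing the noise, upper bound

Let $a(s)=f_+(Y_s)$. By (5.1), (5.4) and Lemma 10,
$$P(a(s_0)\le s_0)\le P(Z\in K)+C\delta.$$
It therefore remains to prove
$$P(W\in K,\ a(s_0)>s_0)\le C\delta.\tag{5.5}$$
The difficulty is that the noise has length about $s_0\sqrt d$. Near a sharp corner of $K$, it can carry $W$ far outside $K$.

Put $A_s=(\xi(Y_s)-\xi(W))\cdot Z$. Subgradients are monotone, so $A_s\ge0$ everywhere. On $\{W\in K\}$, the subgradient inequality gives $A_s\ge a(s)/s$.

**Claim.** *Let $s_0\le s\le s_*$ and $\rho\ge s$. Let $w:\mathbb R^d\to(0,1]$ satisfy $wf_+\le\rho$, and suppose $\log w$ is $(1/\rho)$-Lipschitz. Then*
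$$E[w(Y_s)A_s]\le C\Big[s\rho+\delta+\Big(s\Gamma+\frac{\varepsilon^2}{s^2}+\frac s\rho\Big)Ew(Y_s)\Big].\tag{5.6}$$

To prove this, apply the $k$th coordinate of (2.1) to $g=w\xi_k$ and sum over $k$. With $w$ and $\xi$ evaluated at $Y_s$,
$$(1+s^2)E[w\,\xi\cdot Z]=sE[w\,\xi\cdot Y_s]+sE[w\,\xi\cdot V_s].$$
By (4.1), the first term on the right is at most $s\rho+s\Gamma Ew$. By Lemma 11(b) and (5.3), the second is at most
$$e\,E\big[\sigma_sE[w|\mathcal F]\big]\le C\delta+C(\varepsilon/s)^2Ew.$$
Finally, Gaussian integration by parts gives
$$|E[w(Y_s)\,\xi(W)\cdot Z]|=s\,|E[\xi(W)\cdot\nabla w(Y_s)]|\le(s/\rho)\,Ew(Y_s).$$
These three bounds prove the claim.

Now put $s_j=2^js_0$ and $\rho_j=8^js_0$. Let $J\ge1$ be the largest index with $s_J\le s_*$. Then $4^{-J}\le C\delta$.

On $\{W\in K\}$, the function $a$ is convex and $a(0)=0$. Hence $a(s_j)\ge2a(s_{j-1})$. Consider the first $j\le J$ with $a(s_j)\le\rho_j$, if there is one. This shows that the event in (5.5) is covered by
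$$\Omega_j=\{W\in K,\ \rho_j/4<a(s_j)\le\rho_j\}\quad(1\le j\le J),\qquad\Omega_*=\{W\in K,\ a(s_J)>\rho_J\}.$$

For $\Omega_j$, take $s=s_j$, $\rho=\rho_j$ and $w=e^{-|f|/\rho}$. Then $Ew(Y_s)\le C\Gamma\rho$ by (5.2) and (5.4). On $\Omega_j$ we have $w(Y_s)A_s\ge\rho/(4es)$. Markov's inequality and (5.6) give
$$P(\Omega_j)\le C\Big(s^2+\frac{\delta s}\rho+\Gamma^2s^2+\frac{\Gamma\varepsilon^2}s+\frac{\Gamma s^2}\rho\Big)\le C\big(\Gamma^2s_j^2+2^{-j}\delta\big).$$
These bounds sum to at most $C\delta$, because $\Gamma^2s_*^2=\delta$.

For $\Omega_*$, take $s=s_J$, $\rho=\rho_J$ and $w=\rho/(\rho+f_+)$. On $\Omega_*$ we have $w(Y_s)A_s\ge\rho/(2s)$. Using $w\le1$ in (5.6), we get
$$P(\Omega_*)\le C\frac s\rho(s\rho+1)\le C(s_*^2+4^{-J})\le C\delta.$$
This proves (5.5), and with it Theorem 1. $\square$

## 6. Proof of Theorem 3

**The vector $W$.** By Nazarov [Na], there is a polyhedron $K$ whose facets $Q_i\subset\{n_i\cdot y=h_i\}$ satisfy $\sum_i\int_{Q_i}\phi\ge c\Gamma$. Put
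$$\beta_i(x)=\frac{e^{T(n_i\cdot x-h_i)}}{\sum_je^{T(n_j\cdot x-h_j)}}.$$
As $T\to\infty$, $\beta_i\to1$ on the relative interior of $Q_i$. Fix $T$ so large that $\sum_i\int_{Q_i}\beta_i\phi\ge c\Gamma/2$. All derivatives of $\log\beta_i$ of positive order are bounded.

Let $X$ be standard normal. Given $X$, choose a label $\iota=i$ with probability $\beta_i(X)$. Obtain $W$ by moving $X$ along $n_\iota$ to one of the two adjacent hyperplanes of $\{n_\iota\cdot y\in h_\iota+r\mathbb Z\}$, with probabilities chosen so that $E[W|X,\iota]=X$. Let $\mathcal F=\sigma(\iota,W)$.

With respect to surface measure on these hyperplanes, $(\iota,W)$ has density $r\varrho_i(w)$, where
$$\varrho_i(w)=\int_{-1}^1(1-|u|)\,(\beta_i\phi)(w+run_i)\,du.$$
Both $K$ and its interior are convex, and they have the same Gaussian measure. By Fatou's lemma, for small $r$,
$$2d_c(W,Z)\ge P(W\in\partial K)\ge r\sum_i\int_{Q_i}\varrho_i\ge c\Gamma r/4 .$$

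Below, $O(r^2)$ denotes a quantity bounded by $r^2$ times a polynomial in $|W|$ that depends only on $K$ and $T$. Given $\mathcal F$, we have $X=W+run_\iota$, where $u$ has density proportional to the integrand defining $\varrho_\iota(W)$. Hence
$$E[X-W|\mathcal F]=O(r^2),\qquad\nabla\log\varrho_\iota(W)=E[\nabla\log\beta_\iota(X)-X\mid\mathcal F].\tag{6.1}$$
The first three derivatives of $\log\varrho_i$ grow at most polynomially, uniformly in $r\le1$.

We now define $d+1$ moves, each of which gives an antisymmetric triple.

**Moves $\ell=1,\dots,d$.** Complete $e_1=n_\iota$ to an orthonormal basis depending only on $\iota$. Let $z_1=r$, and let $z_\ell=r^2$ for $\ell\ge2$. Propose $w'=W\pm z_\ell e_\ell$ with a fair sign. Accept with Barker's probability $\varrho_\iota(w')/(\varrho_\iota(W)+\varrho_\iota(w'))$. This move is reversible. Put $G_\ell=2D/z_\ell^2$. Taylor expansion of the acceptance probability gives
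$$2E[G_\ell|\mathcal F]=e_\ell e_\ell^T\nabla\log\varrho_\iota(W)+O(r^2),\qquad E[G_\ell D^T|\mathcal F]=e_\ell e_\ell^T+O(r^2).$$

**Move $0$.** Let $(\iota',W')$ be a conditionally independent copy of $(\iota,W)$ given $X$. Put $G_0=\frac12(\nabla\log\beta_{\iota'}-\nabla\log\beta_\iota)(X)$. Using $\sum_i\nabla\beta_i=0$, the unbiasedness of the rounding, and (6.1), we get
$$2E[G_0|\mathcal F]=-E[\nabla\log\beta_\iota(X)|\mathcal F],$$
$$2E[G_0D^T|\mathcal F]=-E[\nabla\log\beta_\iota(X)(X-W)^T|\mathcal F]=O(r^2).$$

**Mixing the moves.** Choose move $\ell$ with probability $q_\ell$, where $q_0=q_1=r^4$ and $q_\ell=1/(2d)$ for $\ell\ge2$. Set $G=G_\ell/q_\ell$. With the remaining probability, set $W'=W$ and $G=0$.

Summing the formulas above and using (6.1) gives $R=O(r^2)$ and $\mathcal E=O(r^2)$. Each $G_\ell$ is bounded. For small $r$,
$$E[|G|^2|\mathcal F]\le\sum_\ell q_\ell^{-1}\sup|G_\ell|^2\le5r^{-6},\qquad E[|D|^6|\mathcal F]\le66r^{10}.$$
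Hence $B\le330r^4$. $\square$

## 7. Proofs of the corollaries

**Corollary 4.** We have $E[GG^T|W]=\frac12(I_d+\mathcal E)\Lambda^{-T}$ and $E[DD^T|W]=2\Lambda(I_d+\mathcal E)$. Therefore $B\le b(1+|\mathcal E|)^2$, where $b=\|\Lambda\|_{\rm op}\|\Lambda^{-1}\|_{\rm op}\,dr^4$. We may assume $\|\mathcal E\|_2\le1$. Then $E(B/b-1)_+\le3\|\mathcal E\|_2$, and Theorem 1 applies. $\square$

**Corollary 5.** We use a martingale form of Chatterjee's resampling construction [C]. Put $\eta=\sqrt n\,r\bar r$, and assume $\eta\le1$. Let
$$\Psi_i=E[\Psi|X_1,\dots,X_i],\qquad D_i=\Delta_i\Psi,\qquad G_i=\Delta_i\Psi_i.$$
For a uniform index $\iota$, set $W'=W+D_\iota$ and $G=\frac n2G_\iota$. Swapping $X_\iota$ with its copy shows that this triple is antisymmetric.

Let $\mathcal F=\sigma(X_1,\dots,X_n)$ and $E'=E[\,\cdot\,|\mathcal F]$. Since $E'G_i=\Psi_{i-1}-\Psi_i$, we have $R=0$. Define
$$T_1=\tfrac12\sum_iE'G_iD_i^T,\qquad T_2=\tfrac12\sum_iE'G_iG_i^T,\qquad T_3=\sum_iE'|D_i|^6.$$
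Then $\mathcal E=T_1-I_d$ and $B=\frac12\|T_2\|_{\rm op}T_3$. Antisymmetry gives $ET_1=-2E[GW^T]=I_d$. Orthogonality of martingale differences gives $ET_2=I_d$.

The differences of $\Psi_i$ are either zero or conditional expectations of those of $\Psi$. They therefore obey the same $L^{12}$ bounds. In particular, taking the trace of $ET_2$ gives $2d\le nr^2$.

By Hölder's inequality, resampling one input changes $T_1$ and $T_2$ by at most $Cr\bar r$ in $L^2$. It changes $T_3$ by at most $Cr^5\bar r$. The Efron–Stein inequality gives
$$\|T_1-I_d\|_2+\|T_2-I_d\|_2+r^{-4}\|T_3-ET_3\|_2\le C\eta.\tag{7.1}$$

Take $b=nr^6$. Then $b\ge ET_3$ and $b\ge r^4$, and
$$B/b\le(1+|T_2-I_d|)\,(1+|T_3-ET_3|/b).$$
Hence $E(B/b-1)_+\le C\eta$. Also $(db)^{1/4}\le\sqrt n\,r^2\le\eta$. Theorem 1 completes the proof. $\square$

**Corollary 6.** Put $\eta=\sqrt n\,r(r+nr_2)$, $\;\pi^{ij}=\pi\circ(i\,j)$ and $\Psi_i=E[\Psi|\pi(1),\dots,\pi(i)]$. The function $\Psi_i$ is an average of right translates of $\Psi$, so it obeys the same difference bounds.

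For $j$ uniform on $\{i,\dots,n\}$, let
$$D_i=\Psi(\pi^{ij})-\Psi(\pi),\qquad G_i=\Psi_i(\pi^{ij})-\Psi_i(\pi).$$
The map $\pi\mapsto\pi^{ij}$ is a measure-preserving involution. With $\mathcal F=\sigma(\pi)$, we again have $E'G_i=\Psi_{i-1}-\Psi_i$. So the previous proof applies once we establish (7.1).

In each of $T_1,T_2,T_3$, the pair $(i,j)$ has weight $1/(n-i+1)$, and these weights sum to $n$. The pairs containing $k$ have total weight at most
$$u_k=1+\log\frac n{n-k+1},\qquad\text{and}\qquad\sum_ku_k^2\le Cn.$$
Replace $\pi$ by $\pi^{kl}$. For pairs disjoint from $\{k,l\}$, this changes $D_i$ and $G_i$ by at most $r_2$. Thus $T_1$, $T_2$ and $r^{-4}T_3$ each change by at most $Cr\,(nr_2+(u_k+u_l)r)$.

The Poincaré inequality for random transpositions [DS] states that
$$E|T-ET|^2\le\frac1{2n}\sum_{k<l}E|T(\pi^{kl})-T(\pi)|^2.$$
This gives (7.1). $\square$

**Corollary 7.** (a) Let $q_i$ be the order of $W_i$, and let $\mathsf D$ be the Malliavin derivative. Malliavin integration by parts shows that $\tau_{ij}=q_i^{-1}\langle\mathsf DW_i,\mathsf DW_j\rangle$ satisfies the hypothesis of Theorem 2. Nourdin and Rosiński [NR, proof of Theorem 4.3] show that $\|\tau-I_d\|_2^2\le E|W|^4-E|Z|^4$.

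(b) We may assume $n\ge2$. Let $\partial_{ab}$ denote differentiation along $U\exp(t(e_ae_b^T-e_be_a^T))$. Then $\sum_{a<b}\partial_{ab}^2W=-(n-1)W$. Integration by parts for Haar measure gives the Stein kernel
$$\tau_{ij}=\frac1{n-1}\sum_{a<b}\partial_{ab}W_i\,\partial_{ab}W_j=\frac{n\delta_{ij}-\operatorname{tr}(A_iUA_jU)}{n-1}.$$
Chatterjee and Meckes [CM] show that $E(\operatorname{tr}(A_iUA_jU)-\delta_{ij})^2\le C$. Hence $\|\tau-I_d\|_2\le Cd/n$, and Theorem 2 applies. $\square$

## References

- [Ba] K. Ball, The reverse isoperimetric problem for Gaussian measure, *Discrete Comput. Geom.* 10 (1993).
- [Be] V. Bentkus, On the dependence of the Berry–Esseen bound on dimension, *J. Statist. Plann. Inference* 113 (2003).
- [Bo] T. Bonis, Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem, *Probab. Theory Related Fields* 178 (2020).
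- [C] S. Chatterjee, A new method of normal approximation, *Ann. Probab.* 36 (2008).
- [CM] S. Chatterjee, E. Meckes, Multivariate normal approximation using exchangeable pairs, *ALEA* 4 (2008).
- [CYZ] Z.-J. Cai, J.-C. Yang, Z.-S. Zhang, Improved Berry–Esseen bounds for multivariate nonlinear statistics in convex distance, arXiv:2610.10022.
- [DS] P. Diaconis, M. Shahshahani, Generating a random permutation with random transpositions, *Z. Wahrsch. Verw. Gebiete* 57 (1981).
- [FK] X. Fang, Y. Koike, Large-dimensional central limit theorem with fourth-moment error bounds on convex sets and balls, arXiv:2009.00339.
- [FR] X. Fang, A. Röllin, Rates of convergence for multivariate normal approximation with applications to dense graphs and doubly indexed permutation statistics, *Bernoulli* 21 (2015).
- [G] F. Götze, On the rate of convergence in the multivariate CLT, *Ann. Probab.* 19 (1991).
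- [HMP] R. Herry, D. Malicet, G. Poly, Superconvergence phenomenon in Wiener chaoses, *Ann. Probab.* 52 (2024).
- [KP] M. Kasprzak, G. Peccati, Vector-valued statistics of binomial processes: Berry–Esseen bounds in the convex distance, arXiv:2203.13137.
- [L] Ling, The multivariate Berry–Esseen theorem with an absolute constant, arXiv:2611.02195.
- [LNP] M. Ledoux, I. Nourdin, G. Peccati, Stein's method, logarithmic Sobolev and transport inequalities, *Geom. Funct. Anal.* 25 (2015).
- [M] E. Meckes, Linear functions on the classical matrix groups, arXiv:math/0509441.
- [Na] F. Nazarov, On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure, *Lecture Notes in Math.* 1807 (2003).
- [NPS] I. Nourdin, G. Peccati, Y. Swan, Entropy and the fourth moment phenomenon, *J. Funct. Anal.* 266 (2014).
- [NPY] I. Nourdin, G. Peccati, X. Yang, Multivariate normal approximation on the Wiener space: new bounds in the convex distance, *J. Theoret. Probab.* 35 (2022).
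- [NR] I. Nourdin, J. Rosiński, Asymptotic independence of multiple Wiener–Itô integrals and the resulting limit laws, *Ann. Probab.* 42 (2014).
- [Nu] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer (2006).
- [RR] G. Reinert, A. Röllin, Multivariate normal approximation with Stein's method of exchangeable pairs under a general linearity condition, *Ann. Probab.* 37 (2009).
- [St] K. Stewart, Total variation approximation of random orthogonal matrices by Gaussian matrices, arXiv:1704.06641.
- [SZ] Q.-M. Shao, Z.-S. Zhang, Berry–Esseen bounds of normal and non-normal approximation for unbounded exchangeable pairs, arXiv:1710.01554.
- [TYD] P. Tian, F. Yang, P. Ding, Stratified permutational Berry–Esseen bounds and their applications to statistics, arXiv:2503.13986.
- [Z] M. Zhilova, Sharp and explicit Berry–Esseen inequalities over convex sets, arXiv:2611.13106.
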